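# Partial regularity of free surfaces and cracks for SDRI and Griffith minimizers in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kholmatov and Piovano proved that the model of stress-driven rearrangement instabilities (SDRI) has minimizers in $\mathbb R^n$, and that their free surfaces and cracks form an essentially closed, Ahlfors regular set. For elliptic surface tensions we prove that this set is locally one $C^{1,\alpha}$ graph, or two ordered $C^{1,\alpha}$ graphs, outside a closed set of Hausdorff dimension less than $n-1$. No graph, connectedness or separation hypothesis is made. As a special case we obtain partial regularity of the crack of Griffith minimizers in every dimension.

## 1. Introduction

### 1.1. Setting

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be bounded and open, and write $\mathcal H=\mathcal H^{n-1}$. A *pair* $(A,u)$ consists of a set $A\subset\Omega$ of finite perimeter in $\Omega$ and a function $u\in GSBD^2(\Omega)$ with $\mathcal H(J_u)<\infty$ and $u=0$ a.e. outside $A$. Its strain is denoted by $Eu$. Put
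$$K_0=\Omega\cap\big(\partial^*A\cup(A^{(1)}\cap J_u)\big),\qquad \theta=1\text{ on }\partial^*A,\qquad\theta=2\text{ on }A^{(1)}\cap J_u .$$
Let $\nu$ be a unit normal to $K_0$, and let $K$ be the support in $\Omega$ of $\mathcal H\llcorner K_0$. The energy in a Borel set $Y$ is
$$F(Y)=F(A,u;Y)=\int_Y\mathbb C(x)Eu:Eu\,dx+\int_{Y\cap K_0}\theta\,\varphi(x,\nu)\,d\mathcal H .$$
We assume throughout, for some $\Lambda\ge1$:

* **(C)** $\mathbb C$ is continuous on $\overline\Omega$, and $\Lambda^{-1}|M|^2\le\mathbb CM:M\le\Lambda|M|^2$ for symmetric $M$.
* **(E)** Each $\varphi(x,\cdot)$ is a norm. For $|\nu|=1$, $\varphi(\cdot,\nu)$ is $\Lambda$-Lipschitz with values in $[\Lambda^{-1},\Lambda]$. The Hessian $D^2_\nu\varphi$ is continuous on $\overline\Omega\times(\mathbb R^n\setminus\{0\})$ and positive definite on $\nu^\perp$.

In the SDRI model of [KP], a crystal $A\subset\Omega$ of prescribed volume has displacement $\tilde u$ and mismatch strain $Eu_0$, where $u_0\in H^1$. Its energy is $F(A,u;\Omega)$ with $u=(\tilde u-u_0)\chi_A$, plus substrate, adhesion and delamination terms. These extra terms are unaffected by changes compactly supported in $\Omega$. When $A=\Omega$, $F$ is the anisotropic Griffith energy.

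### 1.2. Previous results

For the SDRI model, Kholmatov and Piovano [KP] proved in every dimension that minimizers exist, that $\mathcal H(K\triangle K_0)=0$, and that $K$ satisfies density bounds. Existence for voids with Dirichlet data is due to Crismale and Friedrich [CF]. To my knowledge, smoothness of the free surface was known only in the plane under graph or star-shapedness constraints; see [FFLMo, FFLMi].

For the Griffith energy the following is known.

* In every dimension the crack is Ahlfors regular [CFI, CCI, FLS1] and uniformly rectifiable [L].
* In the plane it is $C^{1,\alpha}$ outside a set of dimension less than $1$. This is due to Friedrich, Labourie and Stinson [FLS2, FLS3], after [BIL] for connected cracks. Connected planar cracks are described completely in [LLN].
* In every dimension, Labourie and Lemenant [LL1] proved $\varepsilon$-regularity *assuming that the crack separates the ball*.

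The results in the last two items concern isotropic surface energy. Partial regularity for $n\ge3$ is recorded as open in [LLN] (November 2026).

### 1.3. New results

A point of $K$ is *regular* if, in suitable affine coordinates $(y',y_n)$, it lies in an open cylinder $Z$ where one of the following holds with $C^{1,\alpha}$ functions:

1. $K\cap Z=\operatorname{graph}f$, and $A\cap Z=\{y_n<f\}$ a.e.;
2. $K\cap Z=\operatorname{graph}f^-\cup\operatorname{graph}f^+$ with $f^-\le f^+$, and $Z\setminus A=\{f^-<y_n<f^+\}$ a.e.

The remaining points of $K$ form a relatively closed set $\operatorname{Sing}$.

**Theorem A.** *Assume the hypotheses of [KP] and (E). For every $n\ge2$ and every volume-constrained minimizer of the SDRI energy, $\dim_{\mathcal H}\operatorname{Sing}<n-1$, with $\alpha=1/16$.*

We consider two classes of pairs: the *free class* of all pairs, and the *Griffith class* of pairs with $A=\Omega$. A pair is an *almost-minimizer with gauge $h$* in its class if
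$$F(A,u;B_r(x))\le F(B,v;B_r(x))+h(r)r^{n-1}\tag{1.1}$$
for every $B_r(x)\Subset\Omega$ and every pair $(B,v)$ of that class which agrees with $(A,u)$ outside a compact subset of $B_r(x)$. Here $h$ is nondecreasing with values in $[0,\infty]$, and $h(0+)=0$.

**Theorem B.** *Let $(A,u)$ be an almost-minimizer in either class, with $h(r)=O(r^{\gamma_0})$ as $r\to0$. Let $0<\gamma<\gamma_0$ and $\gamma\le1/4$. Then $\dim_{\mathcal H}\operatorname{Sing}<n-1$, with $\alpha=\gamma/4$.*

*In particular, in every dimension the crack of a Griffith minimizer is an embedded $C^{1,\alpha}$ hypersurface outside a relatively closed set of dimension less than $n-1$.*

The underlying $\varepsilon$-regularity statement is Theorem C in Section 6. All the results are interior, and (E) is an assumption additional to those of [KP]. The exponent is not optimized; in the planar isotropic Griffith case [FLS2] obtains a better one.

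### 1.4. Method and credit

We prove a decay of excess in the manner of De Giorgi, as Ambrosio, Fusco and Pallara did for the Mumford–Shah functional [AFP]. We never show beforehand that $K$ separates. Instead we trap $K$ between two Lipschitz graphs and show that the material between them has superlinearly small volume. Slicing in a slightly oblique direction then shows that the area saved by holes in $K$ is negligible compared with the excess.

Estimating holes by slicing comes from [LL2, L]. Condition (4.1) below is a variant of the normalized jump of [D, FLS2]. Lemma 1 follows the scheme of [DCL, CCI, KP]. Bounding the dimension through porosity follows [D, FLS3].

## 2. Preliminaries

Write $y=(y',y_n)$ and $\pi(y)=y'$. Let $D_t=\{|y'|<t\}\subset\mathbb R^{n-1}$ and $Z_t=D_t\times(-t,t)$. Rigid motions are infinitesimal ones. We use the standard theory of [AFP, DM] and the following facts.

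**(T1)** [CCS] Let $U$ be a bounded Lipschitz domain and $u\in GSBD^2(U)$. There is $v\in H^1(U)$ with $\|Ev\|_2\le C_U\|Eu\|_2$ and $|\{u\ne v\}|\le C_U\mathcal H(J_u)^{n/(n-1)}$. In particular, $u\in H^1(U)$ if $\mathcal H(J_u)=0$.

**(T2)** [CC, Theorem 1.1] Suppose $\|Eu_k\|_2+\mathcal H(J_{u_k})$ is bounded in a ball. Along a subsequence, $Y=\{|u_k|\to\infty\}$ has finite perimeter, and $u_k\to w$ a.e. outside $Y$ for some $w\in GSBD^2$ with $\mathcal H(J_w)<\infty$.

**(T3)** Let $f:D_4\to[-\frac1{10},\frac1{10}]$ be $\frac12$-Lipschitz, let $U=Z_4\cap\{y_n>f\}$, and let $v\in H^1(U)$. Then $v=a+w$ on $U$, with $a$ rigid and $\|w\|_{H^1(Z_4)}\le C(n)\|Ev\|_{L^2(U)}$. Indeed, $U$ is star-shaped with respect to $B_{1/2}(3e_n)$, so its Korn and Poincaré constants are uniform [KO]. One extends $w$ by composing with $y\mapsto(y',f+(f-y_n)/2)$. The same holds below the graph.

**Minimality.** Fix a family of elliptic norms that is compact in $C^2(\mathbb S^{n-1})$. A pair is *$(h,\kappa)$-minimal in $U$* if:

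* (1.1) holds for all balls in $U$, with the constant gauge $h\le1$ and an $x$-independent norm $\varphi$ from this family;
* $\operatorname{osc}_U\mathbb C\le\kappa$.

Until Section 6, constants depend only on $n$, $\Lambda$ and the family. Minimality is preserved by the rescaling $u\mapsto r^{-1/2}u(x+r\,\cdot)$ and by subtracting a rigid motion on $A$.

Comparison with $(A\cup B_t,u\chi_{B_t^c})$, $t\uparrow r$, gives
$$F(B_r(x))\le Cr^{n-1}.\tag{2.1}$$
This also holds for almost-minimizers when $h(r)\le1$. Freezing the norm at $x$ therefore shows that, for small $r$,
$$\text{an almost-minimizer is }\big(h(r)+Cr,\ \operatorname{osc}_{B_r(x)}\mathbb C\big)\text{-minimal in }B_r(x).\tag{2.2}$$

Let $Y_t$ be $B_t$ or $Z_t$, with $t\le4$, contained in a ball where the pair is $(h,\kappa)$-minimal. For every pair $(B,v)$ of the same class and a.e. $t$,
$$F(A,u;Y_t)\le F(B,v;Y_t)+C\mathcal H\big(\partial Y_t\cap\{(\chi_A,u)\ne(\chi_B,v)\}\big)+Ch.\tag{2.3}$$
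To see this, use $(B,v)$ in $Y_t$ and $(A,u)$ outside. For a.e. $t$, both pairs are approximately continuous at $\mathcal H$-a.e. point of $\partial Y_t$.

**Lemma 1.** *There are $\kappa_0,c>0$ such that a $(\kappa_0,\kappa_0)$-minimal pair in $U$ satisfies $\mathcal H(K_0\cap B_r(x))\ge cr^{n-1}$ whenever $x\in K$ and $B_r(x)\subset U$. Consequently $\mathcal H(U\cap(K\triangle K_0))=0$.*

*Proof.* We claim that there is $C_1$ with the following property. For every $\tau<1/4$ and all sufficiently small $\varsigma$, a $(\varsigma^2,\varsigma)$-minimal pair in $B_1$ with $\mathcal H(K_0\cap B_1)\le\varsigma$ satisfies
$$F(B_\tau)\le C_1\tau^n\max\{F(B_1),\varsigma\}.\tag{2.4}$$

Take such pairs with $\varsigma_k\to0$, and let $\varepsilon_k=\max\{F_k(B_1),\varsigma_k\}$. It suffices to prove $\limsup F_k(B_\tau)/\varepsilon_k\le C\tau^n$ along a subsequence. By the relative isoperimetric inequality, $A_k\cap B_1$ or $B_1\setminus A_k$ has volume $o(\varepsilon_k)$. In the first case, (2.3) with the empty pair gives $F_k(B_{1/2})=o(\varepsilon_k)$.

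In the second case, (T1) and Korn's inequality give $u_k=a_k+\sqrt{\varepsilon_k}\,w_k$ outside a set of volume $o(\varepsilon_k)$, with $a_k$ rigid and $w_k\rightharpoonup w$ in $H^1(B_1)$. Hence $Eu_k/\sqrt{\varepsilon_k}\rightharpoonup Ew$. We may assume that $\mathbb C_k$ tends to a constant $\mathbb C_\infty$, that $|\nabla w_k|^2dx\rightharpoonup\lambda$, and that $F_k/\varepsilon_k\rightharpoonup\mu\ge\mathbb C_\infty Ew:Ew\,dx$.

Fix $s\in(\frac12,1)$ with $\lambda(\partial B_s)=0$, and let $\hat w\in H^1(B_1)$ equal $w$ outside $B_s$. Let $\psi$ be a cutoff between $B_s$ and $B_{s+\eta}$. Apply (2.3) to
$$\big(B_1,\ a_k+\sqrt{\varepsilon_k}(\psi\hat w+(1-\psi)w_k)\big),$$
at a radius in $(s+\eta,s+2\eta)$ where the mismatch is $o(\varepsilon_k)$. In the limit,
$$\mu(B_s)\le\int_{B_s}\mathbb C_\infty E\hat w:E\hat w+C\lambda(\overline B_{s+2\eta}\setminus B_s).$$
Let $\eta\to0$. Then $w$ minimizes the elastic energy in $B_s$, and $\mu=\mathbb C_\infty Ew:Ew\,dx$ there. Interior regularity gives $\mu(\overline B_\tau)\le C\tau^n$, which proves the claim.

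Take $C_1\tau\le1/\Lambda$ and a small $\varsigma<\omega_{n-1}$. By (2.4), the inequality $F(B_r(x))\le\varsigma r^{n-1}/\Lambda$ passes from $r$ to $\tau r$. It is therefore impossible where $K_0$ has density $1$. Such points are dense in $K$, so $F(B_r(x))\ge c_0r^{n-1}$ for all $x\in K$.

Now apply (2.4) and (2.1) with a smaller $\tau$. If $r^{1-n}\mathcal H(K_0\cap B_r(x))$ were small enough, we would get $F(B_{\tau r}(x))<c_0(\tau r)^{n-1}$. This proves the lower bound. The last assertion follows from the density theorem. ∎

Each component of the complement of $K$ is a.e. contained in $A$ or a.e. disjoint from $A$. We call its points *material* or *void* accordingly. By (T1), $u\in H^1_{\rm loc}$ off $K$.

For each direction $\xi$, almost every line parallel to $\xi$ has the following properties:

* it meets $K$ in finitely many points, all in $K_0$;
* $\chi_A$ jumps along it exactly at the points of $\partial^*A$;
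* off $K$, the function $u\cdot\xi$ is absolutely continuous along it, with derivative $Eu\,\xi\cdot\xi$.

## 3. Two compactness lemmas

Let $(A_k,u_k)$ be $(h_k,\kappa_0)$-minimal in a ball $U$, with $h_k\to0$. Along a subsequence, $K_k\to K_\infty$ locally in the Hausdorff sense, $A_k\to A_\infty$ in $L^1$, and $F_k\rightharpoonup\mu$.

By Lemma 1 and (2.1), any weak limit of $\mathcal H\llcorner K_k$ is Ahlfors regular with support $K_\infty$. Hence $K_\infty$ is locally Ahlfors regular and $\mu\ge c\,\mathcal H\llcorner K_\infty$. A ball compactly contained in $U\setminus K_\infty$ is, for large $k$, material or void according to $A_\infty$.

**Lemma 2.** *Let $B\Subset U$ be an open ball meeting $K_\infty$. Then $|A_\infty\cap B|>0$. If $|B\setminus A_\infty|=0$, then $u_k$ cannot converge in measure on $B$ to a function $w\in H^1(B)$.*

*Proof.* If $|A_\infty\cap B|=0$, then (2.3) with the empty pair gives $\mu(B)=0$, which is false.

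Suppose $|B\setminus A_\infty|=0$ and $u_k\to w\in H^1(B)$ in measure. By Korn and Rellich, $u_k\to w$ in $L^2_{\rm loc}(B\setminus K_\infty)$.

Let $B_s=B_s(z)\Subset B$ with $\mu(\partial B_s)=0$. The compact set $K_\infty\cap\partial B_s$ is $\mathcal H$-null. Cover it by a finite union $Y$ of small open balls with $\mathcal H(\partial Y)+|Y|\le\delta$. For small $\eta$, the shell $S=\overline B_{s+\eta}\setminus B_s$ meets $K_\infty$ only inside $Y$. So a neighbourhood of $S\setminus Y$ is material for large $k$.

Let $\psi$ be a cutoff between $B_s$ and $B_{s+\eta}$, and let $O=Y\cup B_{s+\eta}$. Use the competitor with set $A_k\cup O$ and with displacement $w$ on $Y$ and $\psi w+(1-\psi)u_k$ elsewhere. Its surface energy in $\overline O$ is carried by $\partial Y$. Letting $k\to\infty$,
$$\mu(B_s)\le C\int_O|Ew|^2+C\mu(S)+C\delta .$$
Let $\eta\to0$ and then $\delta\to0$. We get $\mu(B_s(z))\le C\int_{B_s(z)}|Ew|^2$ for all $z$ and a.e. $s$. Thus $\mu$ is absolutely continuous in $B$, which contradicts $\mu\ge c\,\mathcal H\llcorner K_\infty$. ∎

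Define the measure $\sigma=|\nu'|^2\,\mathcal H\llcorner K+|Eu|^2dx$, where $\nu=(\nu',\nu_n)$.

**Lemma 3.** *There is $\eta_0\in(0,\kappa_0)$ with the following property. Suppose the pair is $(\eta_0,\kappa_0)$-minimal in $B_{2\rho}(z)$, with $z\in K$ and $\sigma(B_{2\rho}(z))\le\eta_0\rho^{n-1}$. Then $\operatorname{dist}(z+(p,0),K)\le\rho/4$ for all $|p|\le\rho$.*

*Proof.* Take $z=0$, $\rho=1$, and a sequence of counterexamples with $\eta_k\to0$ and $p_k\to p$. Then $0\in K_\infty$, and the closure of $B^0=B_{1/5}((p,0))$ misses $K_\infty$. After subtracting rigid motions, $u_k\to0$ in $H^1(B^0)$.

Let $B^1\Subset B_{1/5}\setminus K_\infty$ be a ball. For $\xi$ near $(p,0)$ we have $B^1+\xi\subset B^0$. By the area formula, the set of $y\in B^1$ for which $[y,y+\xi]$ meets $K_k$ has measure at most
$$C\int_{K_k\cap B_{3/2}}|\nu\cdot\xi|\,d\mathcal H\le C(|\xi_n|+\sqrt{\eta_k}).$$
This is at most $|B^1|/2$ for $\xi$ close enough to $(p,0)$ and $k$ large. So $B^1$ is material if and only if $B^0$ is.

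In the material case, $u_k-a_k\to0$ in $H^1(B^1)$ for some rigid $a_k$. Integrate $Eu_k\,\xi\cdot\xi$ along the segments that miss $K_k$. This shows that the integral of $|a_k\cdot\xi|$ over a set of measure at least $|B^1|/2$ tends to $0$. Since $a_k\cdot\xi$ is affine, it tends to $0$ uniformly on $B^1$. Using $n$ independent vectors $\xi$, we get $a_k\to0$.

Hence either $|A_\infty\cap B_{1/5}|=0$, or $|B_{1/5}\setminus A_\infty|=0$ and $u_k\to0$ in measure on $B_{1/5}$. Both contradict Lemma 2. ∎

## 4. Flat balls and Lipschitz approximation

For $x\in K$ and a unit vector $e$, define the *excess*
$$X(x,r,e)=r^{1-n}\Big(\int_{K\cap B_r(x)}\big(1-(\nu\cdot e)^2\big)d\mathcal H+\int_{B_r(x)}|Eu|^2\Big).$$
The triple $(x,r,e)$ is *$\kappa$-flat* if the *caps* $P^\pm=\{y\in B_r(x):\pm(y-x)\cdot e>\kappa r\}$ miss $K$ and one of the following holds.

* *Type $m=1$.* $P^-$ is material and $P^+$ is void.
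* *Type $m=2$.* Both caps are material, and for some $c^\pm\in\mathbb R^n$,
$$r+r^{-n}\sum_\pm\int_{P^\pm}|u-c^\pm|^2\le\kappa^2|c^+-c^-|^2.\tag{4.1}$$

Put $I=\{-\}$ in type 1 and $I=\{-,+\}$ in type 2. Throughout this section $\kappa$ is small, $(x,r,e)$ is $\kappa$-flat, and the pair is $(\kappa,\kappa)$-minimal in $B_r(x)$.

**Normalization.** Let $L$ be a linear map which sends $e^\perp$ isometrically onto $e_n^\perp$ and sends $D\varphi(e)$ to $\varphi(e)e_n$. Then $(Ly)_n=y\cdot e$, $|\det L|=1$ and $\|L^{\pm1}\|\le C$.

Fix a constant $R\ge60\|L^{-1}\|$ and put $\Psi(y)=\frac RrL(y-x)$. Fix a constant $r_*\le1/4$ with $\Psi(B_{r_*r}(x))\subset B_1$. Replace $A$, $u$, $\varphi$ by
$$\Psi(A),\qquad (R/r)^{1/2}L^{-T}u\circ\Psi^{-1},\qquad\varphi\circ L^T .$$
The strain becomes a multiple of $L^{-T}Eu\,L^{-1}$, so the energy keeps its form, with controlled constants. Excesses with respect to corresponding hyperplanes are comparable.

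The normalized pair is $(C\kappa,C\kappa)$-minimal in $B_{30}$, and there $K\subset\{|y_n|\le\beta\}$ with $\beta=R\kappa$. Also $\sigma(B_{30})\le CX(x,r,e)$. With $\varphi_0=\varphi(e_n)$ we now have $D\varphi(e_n)=\varphi_0e_n$. Ellipticity gives, for $|\nu|=1$ and $p\in\mathbb R^{n-1}$,
$$c|\nu'|^2\le\varphi(\nu)-\varphi_0|\nu_n|\le C|\nu'|^2,\qquad \varphi(-p,1)\le\varphi_0+C|p|^2.\tag{4.2}$$
We work in these coordinates.

**Model pairs.** Take Lipschitz functions $p^i$ and functions $v^i\in H^1$, $i\in I$, with $p^-\le p^+$ in type 2. The associated *model pair* is material with displacement $v^-$ on $\{y_n<p^-\}$ and, in type 2, material with displacement $v^+$ on $\{y_n>p^+\}$. It is void elsewhere. Its surface energy in $Z_t$ is at most $\sum_{i\in I}\int_{D_t}\varphi(-\nabla p^i,1)$. It belongs to the Griffith class if $p^-=p^+$.

For $\xi=(\xi',1)$, let $N_\xi(x')$ be the sum of $\theta$ over the points of $K$ on $\{(x',0)+t\xi:|t|<2\}$. Put $N=N_{e_n}$. For almost every such segment that meets $K$ we have $N_\xi\ge m$. In type 2 this holds because both ends are material, so the segment crosses $\partial^*A$ an even number of times.

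**Lemma 4 (holes).** *There is $C_2$ such that for $C_2\kappa\le s\le\frac1{10}$ there is $\xi=(\xi',1)$ with $|\xi'|\le s$ and*
$$|\{x'\in D_3:N_\xi(x')<m\}|\le C(\kappa/s)^2\int_{B_{30}}|Eu|^2 .$$

*Proof.* In type 1 every segment meets $K$. In type 2 let $b=c^+-c^-$, with $c^\pm$ normalized like $u$. By (4.1), $|b|\ge c/\kappa$. Choose $|\xi'|\le s$ so that $|b\cdot\xi|=|b_n|+s|b'|\ge s|b|$.

On $Z_4\cap\{\pm y_n>1\}$, Korn's inequality gives $u=a^\pm+w$ with $a^\pm$ rigid and $\int|w|^2\le C\int_{B_{30}}|Eu|^2\le C$. By (4.1), $|a^\pm-c^\pm|\le C\kappa|b|$ there. Extend $w$ by $0$.

On a segment that misses $K$, compare the values of $u\cdot\xi$ at the parameters $t$ and $-t$, and average over $t\in(1,2)$. This gives
$$(s-C\kappa)|b|\le C\int_{-2}^2(|Eu|+|w|)\big((x',0)+t\xi\big)\,dt .$$
For $C_2$ large, the left side is at least $cs/\kappa$. Square and integrate in $x'$. ∎

**Lemma 5.** *If, in the original coordinates, $\int_{P^+\cup P^-}|Eu|^2\le\kappa r^{n-1}$, then $X(x,r_*r,e)\le C\sqrt\kappa$.*

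*Proof.* Extend $u$ from each material cap by (T3), and form the model pair with $p^i=0$. It differs from $(A,u)$ only in $\{|y_n|\le\beta\}$. So (2.3) gives $F(Z_t)\le m\varphi_0|D_t|+C\kappa$ for some $t\in(2,3)$. Lemma 4 with $s=\sqrt\kappa$, the area formula and (2.1) give
$$\int_{K\cap Z_t}\theta|\nu_n|\ge\int_{K\cap Z_t}\theta|\nu\cdot\xi|-Cs\ge m|D_t|-C\sqrt\kappa .$$
Multiply by $\varphi_0$, subtract, and use (4.2). We obtain $\sigma(Z_t)\le C\sqrt\kappa$. ∎

Let $G$ be the relatively closed set of $x'\in D_4$ such that $\sigma(B_{2\rho}(z))\le\eta_0\rho^{n-1}$ whenever $z\in K\cap B_7$ and $|z'-x'|<\rho\le8$. The maximal inequality for $\pi_\#(\sigma\llcorner B_{30})$ gives
$$|D_4\setminus G|\le C\sigma(B_{30}).\tag{4.3}$$

**Lemma 6 (envelopes).** *If $G\neq\emptyset$, there are $\frac12$-Lipschitz functions $f^-\le f^+$ from $D_4$ to $[-\beta,\beta]$ such that $K\cap Z_4\subset\{f^-\le y_n\le f^+\}$ and $(x',f^\pm(x'))\in K$ for all $x'\in G$.*

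*Proof.* Let $x'\in G$ and $z_0=y\in K\cap Z_4$. Given $z_j\in K$, put $\rho_j=|z_j'-x'|$. Lemma 3 gives $z_{j+1}\in K$ within $\rho_j/4$ of $(x',(z_j)_n)$. Then $\rho_{j+1}\le\rho_j/4$, and $z_j$ converges to a point $z$ with
$$z\in K,\qquad z'=x',\qquad|z_n-y_n|\le\tfrac13|y'-x'|.\tag{4.4}$$
Since $0\in K$, the fibre of $K$ over $x'$ is nonempty. Let $t^+(x')$ and $t^-(x')$ be its largest and smallest heights, and set
$$f^+(y')=\beta\wedge\inf_{x'\in G}\big(t^+(x')+\tfrac12|y'-x'|\big),\qquad f^-(y')=(-\beta)\vee\sup_{x'\in G}\big(t^-(x')-\tfrac12|y'-x'|\big).$$
By (4.4), $K\cap Z_4$ lies between these graphs, and $t^\pm$ are $\frac13$-Lipschitz on $G$. Hence $f^\pm=t^\pm$ on $G$, and $f^-\le f^+$ by the triangle inequality. ∎

Now assume, for some $\varepsilon>0$,
$$(x,r,e)\text{ is }\kappa\text{-flat},\qquad X(x,r,e)\le\varepsilon\le\kappa,\qquad\text{the pair is }(\kappa\varepsilon,\kappa)\text{-minimal in }B_r(x).\tag{$*$}$$

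The regions of $Z_4$ below $f^-$ and above $f^+$ are connected and miss $K$. So each is material or void like the corresponding cap. By (T1) and (T3), on the region with index $i\in I$ we have $u=a^i+w^i$, with $a^i$ rigid. Over $G$ the graphs lie in $K$, so they have the same normals as $K$ a.e. Together with (4.3), this gives
$$\|w^i\|^2_{H^1(Z_4)}+\int_{D_4}|\nabla f^\pm|^2\le C\varepsilon.\tag{4.5}$$

Define the *sheets* $g^i$, $i\in I$, as follows. Let $g^-=f^-$. Let $g^+=f^+$ in the free class and $g^+=f^-$ in the Griffith class. In $Z_4$, set
$$M=A\cap\{f^-<y_n<f^+\},\qquad\vartheta=\theta\,\mathcal H\llcorner K-\sum_{i\in I}\mathcal H\llcorner\operatorname{graph}g^i .$$
The model pair with data $(g^i,a^i+w^i)$ is admissible, and it differs from $(A,u)$ only on $M$.

**Lemma 7.** *Assume $(*)$ with $\kappa$ small. There is a Borel set $G_0\subset G$ such that $\vartheta$ vanishes on $\pi^{-1}(G_0)$ and*
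$$|D_3\setminus G_0|+|\vartheta|(Z_3)\le C\varepsilon,\qquad|M\cap Z_3|\le C\varepsilon^{n/(n-1)}.$$

*Proof.* We have $N\ge m$ a.e. on $G$. Let $G_0$ be $G\cap\{N=m\}$ with the null set of exceptional lines removed. Over a point of $G_0$ there are two possibilities:

* the fibre of $K$ is one point, with $\theta=m$;
* $m=2$, and the fibre consists of two points of $\partial^*A$ with void between them.

So $\vartheta$ vanishes over $G_0$, and the slices of $M$ over $G_0$ are null.

Put $b(t)=\int_{D_t}(N-m)^+$ and $Y=D_t\setminus G_0$. Then $|Y|\le C\varepsilon+b(t)$. Since $1\le|\nu_n|+|\nu'|^2$,
$$\int_{K\cap\pi^{-1}(Y)}\theta\,d\mathcal H\le\int_YN+C\varepsilon\le C(\varepsilon+b(t)).$$
The set $\partial^*M\cap Z_t$ lies in the union of $K$ and the graphs of $f^\pm$. Its part over $G_0$ lies in these Lipschitz graphs and has null projection by slicing, so it is $\mathcal H$-null. Therefore
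$$|D_t\setminus G_0|+|\vartheta|(Z_t)+\operatorname{Per}(M;Z_t)\le C(\varepsilon+b(t)).\tag{4.6}$$

Let $\mathsf v(t)=|M\cap Z_t|\le C\beta$. Apply (2.3) to the model pair above, and use (4.2), (4.3) and (4.5). For a.e. $t\in(3,4)$,
$$\varphi_0\big(m|D_t|+b(t)-C\varepsilon\big)\le F(Z_t)\le m\varphi_0|D_t|+C\varepsilon+C\mathsf v'(t).$$
Thus $b\le C(\varepsilon+\mathsf v')$. By (4.6) and the relative isoperimetric inequality, $\mathsf v^{(n-1)/n}\le C(\varepsilon+\mathsf v')$.

If $\mathsf v'>\varepsilon$ a.e. in $(3,4)$, then $(\mathsf v^{1/n})'\ge c$, so $\mathsf v(4)\ge c$. This is false for small $\kappa$. Hence $\mathsf v'(t)\le\varepsilon$ for some $t\in(3,4)$ at which the above inequalities hold, and the lemma follows. ∎

## 5. Decay of the excess

In the original coordinates, define the *void ratio* by $V(x,\rho)=\rho^{-n}|B_{r_*\rho}(x)\setminus A|\le1$ in type 2, and by $V=0$ in type 1. It measures the distance between the two sheets.

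**Proposition 8.** *There is $C_0\ge1$ such that for every $\tau\in(0,r_*]$ and all sufficiently small $\kappa$, depending on $\tau$, condition $(*)$ implies the following, where $V=V(x,r)$.*

*(a) There is a unit vector $e'$ with $|e'-e|\le C_0\sqrt\varepsilon$ and*
$$X(x,\tau r,e')\le C_0\tau\varepsilon+C_0\min\{\varepsilon,V^2\}.$$

*(b) If $V^2\ge\tau\varepsilon$, then $V(x,\tau r)\ge V/(C_0\tau)$.*

*(c) Put $\varpi=C_0\varepsilon^{1/(n+1)}$ and $\mathsf t(y)=(y-x)\cdot e/r$. There is $d\in\mathbb R$, with $|d|\le C_0V+\varpi$ and $V\le C_0|d|+\varpi$, such that*
$$K\cap B_{r_*r}(x)\subset\{|\mathsf t|\le\varpi\}\cup\{|\mathsf t-d|\le\varpi\}.$$
*The part of $B_{r_*r}(x)$ between these two slabs is void.*

*Proof of (c).* Normalize, and let $\bar g^i$ be the mean of $g^i$ on $D_3$. By (4.5), Poincaré's inequality and the Lipschitz bound, $|g^i-\bar g^i|\le C\varepsilon^{1/(n+1)}$ on $D_3$. By Lemmas 1 and 7, every point of $K\cap Z_2$ is within $C\varepsilon^{1/(n-1)}$ of a sheet. Hence
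$$K\cap Z_2\subset\bigcup_{i\in I}\{|y_n-\bar g^i|\le\varpi_1\},\qquad\varpi_1=C\varepsilon^{1/(n+1)}.$$
Since $0\in K$, one of the means has modulus at most $\varpi_1$. In type 1 take $d=0$. In type 2 let $Rd$ be the other mean.

In type 2, the void set in $Z_3$ equals $\{g^-<y_n<g^+\}$ up to volume $C\varepsilon^{n/(n-1)}$. This gives the inequalities between $|d|$ and $V$. If $\bar g^+-\bar g^->3\varpi_1$, the slab $D_2\times(\bar g^-+\varpi_1,\bar g^+-\varpi_1)$ misses $K$, lies between the sheets, and has larger volume than $M\cap Z_3$. It is therefore void.

*Proof of (a) and (b).* Take a sequence of normalized pairs, of one class and one type, satisfying $(*)$ with $\kappa_k\to0$. It suffices to prove (a) and (b) along a subsequence, with $C_0$ independent of $\tau$ and of the sequence.

**Step 1: limits.** We may assume that $\varphi_k\to\varphi_\infty$ in $C^2(\mathbb S^{n-1})$, that $\mathbb C_k$ tends uniformly to a constant $\mathbb C_\infty$, and that
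$$q_k^i=\frac{g^i_k-\bar g_k^i}{\sqrt{\varepsilon_k}}\rightharpoonup q^i\ \text{ in }H^1(D_3),\qquad\frac{w_k^i}{\sqrt{\varepsilon_k}}\rightharpoonup w^i\ \text{ in }H^1(Z_3).$$
In type 2 we may also assume $d_k=(\bar g_k^+-\bar g^-_k)/\sqrt{\varepsilon_k}\to d_\infty\in[0,\infty]$. Then $q^-\le q^++d_\infty$. In the Griffith class, $q^+=q^-$ and $d_k=0$.

Define measures on $D_3$ and $Z_3$ by
$$T_k=\frac1{\varepsilon_k}\pi_\#\big(\theta(\varphi_k(\nu)-\varphi_k(e_n)|\nu_n|)\,\mathcal H\llcorner K_k\big),$$
$$\zeta_k=\frac{\varphi_k(e_n)}{\varepsilon_k}(N-m)\,dx',\qquad\mu_k=\frac{1}{\varepsilon_k}\mathbb C_kEu_k:Eu_k\,dy .$$
Their total variations are bounded. For $\zeta_k$ this follows from Lemma 7, because $(N-m)dx'=\pi_\#(|\nu_n|\vartheta_k)$. Let $T,\zeta,\mu$ be weak limits. For $1<t<3$,
$$\varepsilon_k^{-1}\big(F_k(Z_t)-m\varphi_k(e_n)|D_t|\big)=T_k(D_t)+\zeta_k(D_t)+\mu_k(Z_t).\tag{5.1}$$

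Let $Q(p)=\frac12D^2\varphi_\infty(e_n)(p,0)\cdot(p,0)$, a positive definite form. Let $G_k'$ be the subset of $G_0\cap D_3$ where $|\nabla g_k^i|\le\varepsilon_k^{1/4}$ for all $i\in I$. Then $|D_3\setminus G_k'|\to0$, so $\chi_{G_k'}\nabla q^i_k\rightharpoonup\nabla q^i$. By Taylor expansion,
$$T_k\llcorner G_k'=(1+o(1))\sum_i Q(\nabla q_k^i)\chi_{G_k'}\,dx'.\tag{5.2}$$
Write $Z_t^\pm=Z_t\cap\{\pm y_n>0\}$. Lower semicontinuity gives
$$T\ge\sum_iQ(\nabla q^i)\,dx',\qquad\mu\ge\sum_i\mathbb C_\infty Ew^i:Ew^i\,\chi_{Z_3^i}\,dy.\tag{5.3}$$

**Step 2: $\zeta\ge0$.** Let $0\le\chi\in C^1_c(D_3)$. Fix $s\in(0,\frac1{10})$, and take $\xi=\xi_k$ from Lemma 4. A line parallel to $\xi$ crosses each sheet exactly once. By the area formula,
$$\int\chi\,(N_\xi-m)\,dx'=\int\chi(y'-y_n\xi')\,|\nu\cdot\xi|\,d\vartheta_k(y).$$
For large $k$, only $Z_3$ contributes on the right. The integrand differs from $\chi(y')|\nu_n|$ by at most $C_\chi s$, and $|\vartheta_k|(Z_3)\le C\varepsilon_k$. Lemma 4 therefore gives
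$$\int\chi\,(N-m)\,dx'\ge-C_\chi\big(\kappa_k^2/s^2+s\big)\varepsilon_k .$$
Divide by $\varepsilon_k$, let $k\to\infty$, and then let $s\to0$.

**Step 3: comparison.** Identify $D_t$ with $D_t\times\{0\}\subset Z_t$. Let $\lambda$ be a weak limit of
$$|\zeta_k|+\sum_i\big(|\nabla q_k^i|^2dx'+\varepsilon_k^{-1}|\nabla w_k^i|^2dy\big),$$
and fix $s\in(2,3)$ with $\lambda(\partial Z_s)=0$.

Let $\hat q^i$ equal $q^i$ outside $D_s$ and minimize $\int_{D_s}Q(\nabla\,\cdot)$. By the maximum principle, $\hat q^-\le\hat q^++d_\infty$. Let $\tilde q^i$ be mollifications of $\hat q^i$ with a common kernel; they satisfy the same inequality. Let $\hat w^i\in H^1(Z_3)$ be any function equal to $w^i$ outside $Z_s$.

Take a cutoff $\psi$ between $Z_s$ and $Z_{s+\eta}$, and put
$$p_k^i=(1-\psi)g_k^i+\psi\big(\bar g_k^i+\sqrt{\varepsilon_k}(\tilde q^i+o_k^i)\big),\qquad v^i_k=a_k^i+(1-\psi)w_k^i+\psi\sqrt{\varepsilon_k}\,\hat w^i .$$
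Here $o_k^+=d_\infty-d_k$ if $d_\infty<\infty$, and $o^i_k=0$ in all other cases. For large $k$ we have $p_k^-\le p_k^+$, with equality in the Griffith class. Also $p_k^i\to0$ uniformly.

Outside $Z_{s+\eta}$, this model pair differs from $(A_k,u_k)$ only on $M_k$, and $|M_k\cap Z_3|=o(\varepsilon_k)$. So we can apply (2.3) at some $t_k\in(s+\eta,s+2\eta)$ with error $o(\varepsilon_k)$.

Use (5.1), expand $\varphi_k$ on $D_s$, and use (4.2) outside $D_s$. Let $k\to\infty$ and then $\tilde q^i\to\hat q^i$. The terms containing $\nabla\psi$ disappear by Rellich's theorem. The other contributions from $Z_{t_k}\setminus Z_s$ are at most $C\lambda(\overline Z_{s+2\eta}\setminus Z_s)$. Letting $\eta\to0$,
$$T(D_s)+\zeta(D_s)+\mu(Z_s)\le\sum_i\Big(\int_{D_s}Q(\nabla\hat q^i)+\int_{Z_s^i}\mathbb C_\infty E\hat w^i:E\hat w^i\Big).$$

Take first $\hat w^i=w^i$, and compare with (5.3) and Step 2. We find that $q^i=\hat q^i$, so $q^i$ is $Q$-harmonic in $D_s$. We also find that (5.3) holds with equality on $D_s$ and $Z_s$. General $\hat w^i$ then show that $w^i$ solves $\operatorname{div}(\mathbb C_\infty Ew^i)=0$ in $Z_s^i$, with zero traction on $\{y_n=0\}$. The classical estimates for constant coefficients give
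$$\|q^i\|_{C^2(D_1)}\le C,\qquad\mu(\overline Z_\rho)\le C\rho^n\quad(\rho\le1).\tag{5.4}$$
Equality in (5.3), together with (5.2), also yields
$$\chi_{G_k'}\nabla q_k^i\to\nabla q^i\ \text{ in }L^2(D_2),\qquad T_k(D_2\setminus G_k')\to0.\tag{5.5}$$

**Step 4: conclusion.** Let $e_k'$ be the original normal corresponding to the normalized normal $(-\sqrt{\varepsilon_k}\nabla q^-(0),1)$. By Lemma 7, $\mathcal H(K_k\cap\pi^{-1}(D_2\setminus G_k'))\to0$. So by (5.5), this part of $K_k$ contributes $o(\varepsilon_k)$ to the excess with respect to $e_k'$. Over $G_k'$ we use the sheets. With $\rho=\tau/r_*\le1$, (5.4) and (5.5) give
$$\limsup_k\frac{X(x,\tau r,e_k')}{\varepsilon_k}\le C\tau^{1-n}\Big(\rho^n+\sum_i\int_{D_\rho}|\nabla q^i-\nabla q^-(0)|^2\Big)\le C\tau+C|\nabla(q^+-q^-)(0)|^2.\tag{5.6}$$
In type 1 the last term is absent, and we are done.

In type 2, the functions $(g_k^+-g_k^-)/(\sqrt{\varepsilon_k}(1+d_k))$ converge in $L^2(D_2)$ to the nonnegative $Q$-harmonic function $(q^+-q^-+d_\infty)/(1+d_\infty)$. This is read as $1$ if $d_\infty=\infty$. Let $\ell$ be its value at $0$. By Harnack's inequality, the function is comparable to $\ell$ on $D_1$, and its gradient at $0$ is at most $C\ell$.

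The void set equals $\{g_k^-<y_n<g_k^+\}$ up to volume $o(\sqrt{\varepsilon_k})$. Hence, for $\varrho\in\{1,\tau\}$,
$$\frac{c\,\ell}{\varrho}\le\lim_k\frac{V(x,\varrho r)}{\sqrt{\varepsilon_k}(1+d_k)}\le\frac{C\ell}{\varrho}.\tag{5.7}$$
By (5.4) and (5.7), $|\nabla(q^+-q^-)(0)|^2\le C\lim_k\min\{1,V^2/\varepsilon_k\}$, and (5.6) gives (a). If $V^2\ge\tau\varepsilon_k$ along the sequence, then $\ell>0$, and (5.7) gives (b). ∎

## 6. The ε-regularity theorem

**Theorem C.** *Under the hypotheses of Theorem B there are $\kappa_1,c_1,\bar r>0$ with the following property. Suppose $B_{R_0}(x_0)\subset\Omega$, $R_0\le\bar r$, the triple $(x_0,R_0,e)$ is $\kappa_1$-flat, and $\int_{P^+\cup P^-}|Eu|^2\le\kappa_1R_0^{n-1}$. Then every point of $K\cap B_{c_1R_0}(x_0)$ is regular.*

Fix $\tau\le r_*$ with $2C_0\le\tau^{-\gamma}$. Since $\gamma\le1/4$, we also have $2C_0\tau\le\tau^\gamma$ and $C_0^2\tau\le1$. Fix $\kappa\le\tau/(8\Lambda^2)$ admissible in Proposition 8, and put $\delta=\kappa\tau/(2C_0)$. Constants may now depend on $\tau$ and $\kappa$.

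**Chains.** Suppose $(*)$ holds with $V\le\delta$ and $\varepsilon$ small. By (a) and (c), points $y\in K\cap B_{\tau r}(x)$ satisfy
$$|(y-x)\cdot e'|\le(C_0\delta+2\varpi+C_0\sqrt\varepsilon)\,r\le\kappa\tau r .$$
The old and new caps share the balls $B_{\tau r/8}(x\pm\tau re/2)$. So $(x,\tau r,e')$ is $\kappa$-flat of the same type, provided that (4.1) holds for it in type 2. Repeating this step produces a *chain* $(x,r_j,e_j)$ with $r_j=\tau^jr$.

Let $P_j$ be the material caps on one side of a chain. Korn's inequality and (2.1) give rigid motions $a_j$ with $r_j^{-n}\int_{P_j}|u-a_j|^2\le Cr_j$. The shared balls give $|a_{j+1}-a_j|\le C\sqrt{r_j}$ on $B_{r_j}(x)$. Summing, we get for every constant vector $b$
$$r_j^{-n}\int_{P_j}|u-b|^2\le C\Big(r+r^{-n}\int_{P_0}|u-b|^2\Big).\tag{6.1}$$

In type 1 we have $V=0$, so (a) gives the following statement.

> **(I)** Let $(x,r,e)$ be $\kappa$-flat of type 1, with $X(x,r,e)\le\varepsilon$ and $\varepsilon$ small. Let $\varepsilon_j=\varepsilon$ for all $j$, or $\varepsilon_j=\tau^{\gamma j}\varepsilon$ for all $j$. If the pair is $(\kappa\varepsilon_j,\kappa)$-minimal in $B_{r_j}(x)$ for every $j$, then the chain is infinite, with $X(x,r_j,e_j)\le\varepsilon_j$ and $|e_{j+1}-e_j|\le C_0\sqrt{\varepsilon_j}$.

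*Proof of Theorem C.* We take $\kappa_1$ small. By (2.2), we can then choose $\bar r$ with $\bar r^\gamma\le\kappa_1$ so that the pair is $(\rho^\gamma,\kappa_1)$-minimal in every ball of radius $\rho\le\bar r$ in $\Omega$.

Put $r=r_*R_0/2$ and fix $x\in K\cap B_r(x_0)$. The triple $(x,r,e)$ is $C\kappa_1$-flat. By Lemma 5, $X(x,r,e)\le\varepsilon:=C\sqrt{\kappa_1}$. Also $r^\gamma\le\kappa\varepsilon$.

**Step 1: iteration.** In type 1, apply (I) with $\varepsilon_j=\tau^{\gamma j}\varepsilon$.

In type 2, put $V_j=V(x,r_j)$, and let $J\le\infty$ be the first index with $V_J>\delta$. Set $\varepsilon_0=\varepsilon$ and
$$\varepsilon_{j+1}=\begin{cases}\tau^{\gamma}\varepsilon_j&\text{if }V_j^2<\tau\varepsilon_j,\\ \tau^{-\gamma}\varepsilon_j&\text{otherwise.}\end{cases}$$
We show by induction that, for finite $j\le J$, the triple $(x,r_j,e_j)$ satisfies $(*)$ with $\varepsilon_j$, and
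$$\tau^{\gamma j}\varepsilon\le\varepsilon_j\le(\varepsilon/\tau)^{1/2}\tau^{\gamma j/2}.\tag{6.2}$$

Assume this for the indices below $j$. Part (a) gives $X(x,r_j,e_j)\le\varepsilon_j$. The lower bound in (6.2) is clear. So is the upper bound if the second alternative has not yet occurred.

Suppose it first occurs at $j_0=j-l$. By (b), $V_i^2\ge\tau\varepsilon_i$ implies $V_{i+1}^2\ge V_i^2/\tau\ge\tau\varepsilon_{i+1}$. So the second alternative persists, and $1\ge V_j^2\ge\tau^{1-l}\varepsilon_{j_0}$. Since $2\gamma\le1/2$,
$$\varepsilon_j=\tau^{\gamma l}\,\tau^{-2\gamma l}\varepsilon_{j_0}\le\tau^{\gamma l}(\tau\varepsilon_{j_0})^{-1/2}\varepsilon_{j_0}\le(\varepsilon/\tau)^{1/2}\tau^{\gamma j/2}.$$
This proves (6.2). Hence $\varepsilon_j$ is small and $r_j^\gamma\le\kappa\varepsilon_j$. By (6.1), the left side of (4.1) at scale $r_j$ is at most $C\kappa_1^2|c^+-c^-|^2\le\kappa^2|c^+-c^-|^2$. The induction is complete.

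If $J<\infty$, apply (c) at scale $r_J$. With $\lambda=\delta/(4C_0)\le\tau$ and $\varepsilon$ small, we have $|d|\ge2\lambda$ and $\varpi\le\kappa\lambda$. So $(x,\lambda r_J,\operatorname{sgn}(d)e_J)$ is $\kappa$-flat of type 1. Indeed, its cap on the side of $d$ is void by (c). Its other cap lies in $B_{r_*r_J}(x)\cap\{\operatorname{sgn}(d)\,\mathsf t<-\varpi\}$, a convex set that misses $K$ and meets a material cap. From this triple we continue with (I), using the geometric sequence that starts at $\lambda^{1-n}\varepsilon_J$.

In all cases the normals converge geometrically, up to sign, to a unit vector $e(x)$, and
$$|e(x)-e|\le C\varepsilon^{1/4},\qquad X(x,\rho,e(x))\le C\sqrt\varepsilon\,(\rho/r)^{\gamma/2}\quad(0<\rho\le r).\tag{6.3}$$
Hence $e(\cdot)=\pm\nu$ at $\mathcal H$-a.e. point of $K\cap B_r(x_0)$. Compare (6.3) for two nearby points $x,y$ on $B_{|x-y|}(y)\subset B_{2|x-y|}(x)$, and use Lemma 1. This shows that $e(\cdot)$ is Hölder continuous with exponent $\gamma/4$.

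**Step 2: vertical lines.** Let $\xi_0$ be the unit vector in the direction of $D_\nu\varphi(x_0,e)$, so that $\xi_0\cdot e\ge\Lambda^{-2}$. Every normal $\tilde e$ in the chains satisfies $|\xi_0\cdot\tilde e|\ge1/(2\Lambda^2)\ge4\kappa/\tau$. So if $\rho$ is a radius of the chains and $\tau\rho\le|t|<\rho$, the point $x+t\xi_0$ lies in a cap.

Suppose $x+t\xi_0\in K$ with $0<|t|<r$. Then we started in type 2, $J<\infty$, and $\lambda r_J\le|t|<\tau r_J$. At scale $r_J$ this point has $|\mathsf t|>\varpi$, so (c) forces $\operatorname{sgn}t=\operatorname{sgn}d$. Moreover, for small $t'$ of this sign, $x+t'\xi_0$ lies in a void cap.

Thus the other points of $K$ on this segment all lie on one side of $x$. If there are any, the segment is void immediately on that side.

**Step 3: the graphs.** Normalize $(x_0,r/2,e)$ using the norm $\varphi(x_0,\cdot)$. Then $\xi_0$ becomes vertical. By (6.3) and (2.1), $\sigma(B_{2\rho}(z))\le C\sqrt\varepsilon\rho^{n-1}$ for all $z\in K\cap B_7$ and $\rho\le8$. So $G=D_4$.

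By Lemma 6, the graphs of $f^\pm$ lie in $K$ and enclose $K\cap Z_4$. By Step 2, no point of $K$ lies strictly between them, and the region between them is void. Step 2 also gives $f^-=f^+$ in type 1 and in the Griffith class. The normals of these Lipschitz graphs agree a.e. with the normalized image of the Hölder field $e(\cdot)$. Hence $f^\pm\in C^{1,\gamma/4}$. ∎

## 7. Proof of Theorem B

**Lemma 9 (porosity).** *There is $c\in(0,\frac12)$ such that, for $x\in K$ and $B_r(x)\subset\Omega$ with $r\le c$, some ball $B_{cr}(y)$ with $y\in K\cap B_{r/2}(x)$ misses $\operatorname{Sing}$.*

*Proof.* Otherwise take counterexamples with $c=1/k$, rescale them to $B_1$, and pass to the limit as in Section 3. Then $0\in K_\infty$. Put $B=B_{1/4}$. It suffices to find $\rho>0$, a unit vector $e$, and points $y_k\in K_k\cap B$ such that $(y_k,\rho,e)$ satisfies the hypotheses of Theorem C along a subsequence. We may subtract rigid motions from $u_k$ on $A_k$.

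We first find a rectifiable set $\Gamma\subset K_\infty\cap B$ with $\mathcal H(\Gamma)>0$.

*Case 1: $\operatorname{Per}(A_\infty;B)>0$.* Take $\Gamma=\partial^*A_\infty\cap B$.

Otherwise $|B\setminus A_\infty|=0$, by Lemma 2. For each component $O$ of $B\setminus K_\infty$, Korn's inequality gives rigid motions $a_k^O$ such that $u_k-a_k^O$ is bounded in $H^1_{\rm loc}(O)$. We may assume $a_k^O=0$ for one component. Along a diagonal subsequence, $u_k-a_k^O$ converges a.e. in each $O$, and one of the following holds:

* $a_k^O$ converges;
* $\|a_k^O\|\to\infty$ and $a_k^O/\|a_k^O\|\to a^O\neq0$.

Let $Y$ and $w$ be given by (T2). Up to a null set, $Y$ is the union of the components of the second kind, and $|B\setminus Y|>0$. On the other components, $w\in H^1_{\rm loc}$.

*Case 2: $|Y|>0$.* Take $\Gamma=\partial^*Y\cap B$.

*Case 3: $|Y|=0$.* Take $\Gamma=J_w\cap K_\infty$. It has positive measure by (T1) and Lemma 2.

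By the density theorems, $\mathcal H$-a.e. $y\in\Gamma$ has these properties:

* $\Gamma$ has an approximate tangent plane $e^\perp$ at $y$, where $e$ is $\nu_{A_\infty}$, $-\nu_Y$ or $\nu_w$ in Cases 1, 2, 3 respectively;
* $\mathcal H(B_\rho(y)\cap K_\infty\setminus\Gamma)+\mu(B_\rho(y)\setminus K_\infty)=o(\rho^{n-1})$.

In Case 2 we may also require $a^O(y)\ne0$ for all $O\subset Y$, since a nonzero rigid motion vanishes on a set of dimension at most $n-2$. Fix such a point $y$, and $y_k\in K_k$ with $y_k\to y$.

Since $K_\infty$ is Ahlfors regular, for small $\rho$ the compact sets
$$\hat P^\pm_\rho=\{z\in\overline B_{2\rho}(y):\pm(z-y)\cdot e\ge\kappa_1\rho/2\}$$
miss $K_\infty$. They lie in components $O^\pm$ independent of $\rho$. For large $k$ they miss $K_k$ and contain the caps of $(y_k,\rho,e)$. Also $\limsup_k\int_{\hat P_\rho^\pm}|Eu_k|^2=o(\rho^{n-1})$. It remains to check the type.

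In Case 1, the lower cap is material and the upper cap is void.

In Case 2, take $c^+=a_k^{O^+}(y)$ and $c^-=0$, so that $|c^+|\to\infty$. The left side of (4.1), divided by $|c^+|^2$, has upper limit at most $C\rho^2/|a^{O^+}(y)|^2$ as $k\to\infty$.

In Case 3, take $c^\pm=w^\pm(y)$, which are distinct. Korn's inequality gives rigid motions $a^\pm_\rho$ with $\rho^{-n}\int_{\hat P^\pm_\rho}|w-a_\rho^\pm|^2\le C\rho$. Since $c^\pm$ are the one-sided approximate limits of $w$, $\sup_{\hat P_\rho^\pm}|a_\rho^\pm-c^\pm|\to0$. So $\rho^{-n}\int_{\hat P^\pm_\rho}|w-c^\pm|^2\to0$. Moreover $u_k\to w$ in $L^2(\hat P_\rho^\pm)$.

In Cases 2 and 3, (4.1) therefore holds with $\kappa_1$ for small $\rho$ and large $k$. In every case Theorem C gives a contradiction. ∎

Let $\Sigma\subset\operatorname{Sing}$ be compact, and put $K^\rho=\{y\in K:\operatorname{dist}(y,\Sigma)<\rho\}$. For small $\rho$, let $x_1,\dots,x_l$ be a maximal $2\rho$-separated subset of $\Sigma$. By Lemma 1 and (2.1), $\mathcal H(K^\rho)$ is comparable to $l\rho^{n-1}$.

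By Lemma 9, each of the disjoint balls $B_\rho(x_i)$ contains a ball of radius $c\rho/2$ that is centred on $K$ and misses $K^{c\rho/2}$. Hence
$$\mathcal H(K^{c\rho/2})\le(1-c')\mathcal H(K^\rho),$$
with $c'>0$ independent of $\Sigma$. Iterating, $l\le C_\Sigma\,\rho^{\delta'-(n-1)}$ for some $\delta'>0$ independent of $\Sigma$. Thus $\dim_{\mathcal H}\operatorname{Sing}\le n-1-\delta'$. This proves Theorem B. ∎

## 8. The volume constraint: proof of Theorem A

Let $(A,u)$ be the pair associated with an SDRI minimizer. It minimizes $F(\cdot\,;\Omega)$ under compactly supported changes that preserve $|A|$. We treat the constraint directly, without using the penalized problem of [KP]. In this section constants may depend on the minimizer.

If $\operatorname{Per}(A;\Omega)=0$, then each component of $\Omega$ is either void or carries a minimizer in the Griffith class, and Theorem B applies. So assume $\operatorname{Per}(A;\Omega)>0$. We show that $(A,u)$ is an almost-minimizer in the free class, with $h(r)\le Cr$ for small $r$.

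At $\mathcal H$-a.e. $z\in\Omega\cap\partial^*A$, the following hold for the blow-ups $(A_\rho,u_\rho)$ as $\rho\to0$, in coordinates where $\nu_A(z)=e_n$:

* $A_\rho\to\{y_n<0\}$ in $L^1_{\rm loc}$;
* the energy measures converge to $\varphi(z,e_n)\,\mathcal H\llcorner\{y_n=0\}$;
* $\int|Eu_\rho|^2$ and $\int_{K_0}|\nu'|^2$ tend to $0$ on bounded sets.

Fix two such points $z_1\neq z_2$. Every sufficiently small ball misses a fixed neighbourhood of one of them. Let $z$ be either point.

**Step 1: a volume change $v$ can be made near $z$ at cost $o(|v|^{(n-1)/n})$.**

Choose $\beta_\rho\to0$ so slowly that, in the blow-up, $\mathcal H(K_0\cap B_5\cap\{y_n<-\beta_\rho\})\to0$. Apply (T1) on $(B_4\cap\{y_n<0\})-\beta_\rho e_n$, and then Korn's inequality and reflection. We obtain $v_\rho\in H^1(B_3)$ with
$$\|Ev_\rho\|_2\to0,\qquad|B_3\cap\{y_n<0\}\cap\{u_\rho\ne v_\rho\}|\to0 .$$

Fix $\chi\in C_c^\infty(D_{1/2})$ with $\int\chi=1$. For small $|s|$, replace the pair inside $B_t$ by the set $\{y_n<s\chi(y')\}$ with displacement $v_\rho$. Choose $t\in(1,2)$, independent of $s$, so that the mismatch on $\partial B_t$ is $o(1)$. The volume changes by $s+o(1)$, where the error does not depend on $s$. The energy increases by at most $C|s|+o(1)$.

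Fix a small $s_0>0$. Given a small $v\neq0$, take $\rho=(|v|/s_0)^{1/n}$. Choose $s=\pm s_0+o(1)$ so that the unscaled volume change is exactly $v$. The cost is at most $(Cs_0^{1/n}+o(1))|v|^{(n-1)/n}$. Since $s_0$ is arbitrary, the claim follows.

A competitor in $B_r(x)$ changes the volume by at most $\omega_nr^n$. Restoring the volume near $z_1$ or $z_2$ shows that $(A,u)$ is an almost-minimizer with some gauge $h$, $h(0+)=0$.

**Step 2: $u$ is square integrable near $z$.**

Lemma 1 now applies. It shows that $(z,2r,e_n)$ is $o(1)$-flat of type 1, with excess $o(1)$, as $r\to0$. Take the constants of Section 6 with $\gamma=1/4$. Fix $\varepsilon$ small, and then $r$ small. By (2.2), statement (I) with $\varepsilon_j=\varepsilon$ applies to $(x,r,e_n)$ for every $x\in K\cap B_r(z)$.

The first material caps of these chains all lie in the material cap of $(z,2r,e_n)$, where $u\in H^1$. So (6.1) gives $\int_{P_j^-}|u|^2\le Cr_j^n$, uniformly in $x$ and $j$.

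Let $y\in B_{r/2}(z)$ be material. Let $x$ be a nearest point of $K$, put $d=|x-y|$, and choose $j$ with $\tau r_j<2d\le r_j$. The ball $B_d(y)\subset B_{r_j}(x)$ is material, so it misses the void cap. Since $d>4\kappa r_j$, it follows that $B_{d/2}(y)\subset P_j^-$. Hence $\int_{B_{d/2}(y)}|u|^2\le Cd^n$. The Vitali covering lemma now gives $u\in L^2(B_{r/2}(z))$.

**Step 3: a volume change $v$ can be made near $z$ at cost $C|v|$.**

Choose $b\in C_c^\infty(B_{r/2}(z);\mathbb R^n)$ with $\int_A\operatorname{div}b\ne0$. Put
$$\Phi_t=\mathrm{id}+tb,\qquad A_t=\Phi_t^{-1}(A),\qquad u_t=(D\Phi_t)^T\,u\circ\Phi_t .$$
Off the closed set $\Phi_t^{-1}(K)$, the function $u_t$ is in $H^1_{\rm loc}$, and
$$Eu_t=(D\Phi_t)^T(Eu\circ\Phi_t)D\Phi_t+t\sum_{l=1}^n(u_l\circ\Phi_t)D^2b_l .$$
By Step 2 this belongs to $L^2$. Since $\Phi_t^{-1}(K)$ is rectifiable with finite measure, slicing shows that $(A_t,u_t)$ is a pair. Its discontinuities lie in $\Phi_t^{-1}(K)$, with multiplicity at most $\theta\circ\Phi_t$.

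The surface energy increases by at most $C|t|$, since $\varphi$ is Lipschitz. By the formula for $Eu_t$, the elastic energy increases by at most
$$C|t|+C\sup|\mathbb C\circ\Phi_t^{-1}-\mathbb C| .$$
If $\mathbb C$ is Lipschitz, this already gives the claim, because $\frac d{dt}|A_t|\neq0$ at $t=0$. For $\mathbb C$ merely continuous we add the following step.

**Step 4: continuous coefficients.** We show that the cost is at most $C|v|^{1-1/(2n)}$. For this we need more integrability of $u$ near $z$.

In the chains of Step 2 we may take $\kappa$ as small as we like, after decreasing $\varepsilon$ and $r$. So, near $z$, the material set is a Reifenberg flat domain with arbitrarily small constant, and its boundary is $K$. Such a domain is locally uniform, so Korn's inequality and Sobolev extension hold on it [J, DMu]. Thus $u$ is the restriction of an $H^1$ function near $z$. Outer variations preserve the volume, so $\int_A\mathbb CEu:E\psi=0$ for all $\psi\in H^1$ supported near $z$.

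We claim that, for every $\epsilon>0$ and in a smaller neighbourhood of $z$,
$$\int_{B_\rho(x)}|Eu|^2\le C\rho^{n-\epsilon}\qquad(x\in K).\tag{8.1}$$
It is enough to show, for each fixed small $\tau'$, that $\int_{B_{\tau'\rho}(x)}|Eu|^2\le C(\tau')^n\int_{B_\rho(x)}|Eu|^2$ once the flatness and $\operatorname{osc}\mathbb C$ are small enough, with $C$ independent of $\tau'$.

Take a sequence of such balls with flatness and oscillation tending to $0$, rescaled to $B_1$ with unit energy. After subtracting rigid motions, the solutions extend to functions $w_k$ bounded in $H^1(B_c)$, for a fixed $c>0$. A weak limit $w$ solves a constant-coefficient traction-free problem in a half-ball. Testing with $\psi(w_k-w)$, where $\psi$ is a cutoff, gives local convergence of the energies. Smoothness of $w$ gives the decay, and iteration gives (8.1).

Let $d=\operatorname{dist}(\cdot,K)$. Interior $L^p$ estimates for systems with continuous coefficients and (8.1) show that, for each $p<\infty$, the mean of $|Eu|^p$ on $B_{d(y)/2}(y)$ is at most $C_p\,d(y)^{-p\epsilon/2}$. Ahlfors regularity gives $|\{d<\rho\}|\le C\rho$ near $z$. Choosing $\epsilon<2/p$, we get $Eu\in L^p$ near $z$. By [J, DMu] again, $u|_A$ extends to some $\bar u\in W^{1,p}$ near $z$.

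Take $p=4n$, and choose $b$ as in Step 3 with support in this neighbourhood. There, use the pair $(A_t,\bar u\chi_{A_t})$. The surface energy increases by at most $C|t|$. The elastic energy increases by at most
$$C\int_{A_t\setminus A}|E\bar u|^2\le C|t|^{1-2/p}=C|t|^{1-1/(2n)} .$$

**Conclusion.** Restoring a volume $|v|\le\omega_nr^n$ near $z_1$ or $z_2$ costs at most $Cr^n$ for Lipschitz $\mathbb C$, and at most $Cr^{n-1/2}$ in general. So the gauge announced at the start of this section is $h(r)\le Cr$ in the first case, and it is replaced by $h(r)\le Cr^{1/2}$ under (C) alone. In both cases Theorem B applies with $\gamma=1/4$, that is, $\alpha=1/16$. This proves Theorem A. ∎
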